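\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{twothm}{Theorem \ref{two}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\boldhead}[1]{\par\bigskip\noindent{\large\bfseries #1}\par\smallskip\noindent\ignorespaces}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\title{Flat surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

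\begin{abstract}
We study the question of whether every surface bundle over a surface has a flat connection. We answer it for fibers of genus two: every oriented genus two bundle over a closed oriented surface of genus at least two has a smooth flat connection.

For fibers of any genus, we prove flatness under a condition on the monodromy of a single pair of loops. The condition allows torsion, Dehn twists and partial pseudo-Anosov maps, and does not require stabilizing or covering the base.
\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, let $\Diff(S)$ be its group of orientation preserving $C^\infty$ diffeomorphisms, and let $\Mod(S)=\pi_0\Diff(S)$. By \cite{EE}, an oriented $S$-bundle over a manifold $\Sigma$ is determined by its monodromy
$$\rho:\pi_1(\Sigma)\to\Mod(S).$$
The bundle is \emph{flat} if it has a smooth foliation complementary to the fibers, or equivalently if $\rho$ lifts to $\Diff(S)$. The following question is posed in \cite{BCS}; see also \cite{KM,MT}.

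\begin{question}\label{q}
Is there a surface bundle over a surface, with closed fiber, that is not flat?
\end{question}

Throughout, the base $\Sigma$ is a closed oriented surface of genus $h\geq2$.

\boldhead{Summary of results}
\textbf{Fibers of genus two.} In this case we settle Question \ref{q}.

\begin{theorem}\label{two}
If $g=2$, then every homomorphism $\pi_1(\Sigma)\to\Mod(S)$ lifts to $\Diff(S)$.
\end{theorem}

\noindent\textbf{Fibers of arbitrary genus.} The \emph{pieces} of a mapping class $\phi$ are the components of the complement of its canonical reduction system. Each is periodic or pseudo-Anosov. Call a pair $(\psi,\phi)$ of mapping classes \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] Either $\phi$ has infinite order, or it preserves a non-orientable minimal filling lamination.
\item[(G2)] If $\nu$ is the attracting lamination of a pseudo-Anosov piece of $\phi$, then $\psi\nu$ is not the repelling lamination of a piece of $\phi$, and its supporting subsurface is not a periodic piece of $\phi$.
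\end{itemize}

\begin{theorem}\label{main}
Let $g\geq2$. Suppose that two simple loops in $\Sigma$ cross once, at the base point, and that their monodromies form a good pair. Then the bundle is flat.
\end{theorem}

\begin{corollary}\label{cor}
A bundle is flat if the monodromy of some nonseparating simple loop is pseudo-Anosov or has a power that is a nontrivial multitwist.
\end{corollary}

For $g\geq3$ this falls short of a complete answer, since we do not treat bundles for which no pair of loops is good.

\medskip\noindent\textbf{Outline.} We must solve $\alpha\beta\alpha^{-1}=c\beta$, where $c$ is the product of the commutators belonging to the other handles. Section \ref{correct} shows that suitable approximate solutions can be made exact. Section \ref{lam} constructs a filling $\phi$-invariant lamination $\lambda$, and Section \ref{track} chooses $c$ so that $c\beta$ can preserve a copy of $\lambda$. In Section \ref{approx} we take $\beta$ to preserve a foliation transverse to $\lambda$, and obtain $\alpha$ by stretching along $\lambda$. Section \ref{genustwo} deduces Corollary \ref{cor} and Theorem \ref{two}.

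\section{Flat bundles: known results}

Morita \cite{Mo} found non-flat surface bundles over $6$-dimensional bases, and Markovi\'c \cite{Ma} showed that in large genus $\Mod(S)$ does not lift even to homeomorphisms. Finite subgroups do lift \cite{Ke}. For abelian subgroups, which account for bundles over the torus, see the references in \cite{BCS}.

Kotschick and Morita \cite{KM} proved that a bundle over a surface becomes flat after fiber sum with a trivial bundle over a surface of large genus. Further flat examples appear in \cite{Ba,Bo}. In the other direction, Bestvina, Church and Souto \cite{BCS} obstructed flat connections that preserve a given section or a given symmetry of the fiber.

We use Nielsen--Thurston theory and train tracks as in \cite{CB,HT,PH}, the density of diffeomorphisms among homeomorphisms of a surface, and the following facts. Distances between maps are $C^0$ distances.
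\begin{itemize}
\item[(F1)] A compactly supported diffeomorphism of $\R^2$ is a product of two commutators of such diffeomorphisms (\cite[Theorem 1.18]{BIP} and \cite{Sm}).
\item[(F2)] Given finitely many distinct points $x_i$ and distinct points $z_i$ with $d(x_i,z_i)<r$, where $r$ is small, some diffeomorphism within $2\pi r$ of the identity sends each $x_i$ to $z_i$ \cite{NS}.
\item[(F3)] Let a compact set be covered by two open sets. A diffeomorphism supported in the compact set and close to the identity is a product of two diffeomorphisms close to the identity, supported in fixed compact subsets of the open sets (\cite{EK} and smoothing).
\item[(F4)] Let $\nu$ be the support of a measured lamination. A hyperbolic structure on the completion of $S\setminus\nu$ extends to $S$ if its closed boundary components have equal lengths and its crowns have zero metric residue, for instance if they are regular \cite{CF}.
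\end{itemize}

\section{Correcting approximate solutions}\label{correct}

Write $[x,y]=xyx^{-1}y^{-1}$. Choose generators of $\pi_1(\Sigma)$ with $[a_1,b_1]=\prod_{i\geq2}[a_i,b_i]$ such that $(\psi,\phi)=(\rho(a_1),\rho(b_1))$ is good. We may replace $a_1$ by $b_1^na_1$ and conjugate the other generators by $b_1^n$. We call this \emph{twisting the generators}.

Call $c$ \emph{admissible} if it is given as $\prod_{i\geq2}[A_i,B_i]$, with $A_i,B_i$ diffeomorphisms in the classes $\rho(a_i),\rho(b_i)$. It suffices to find diffeomorphisms $\alpha\in\psi\phi^m$ and $\beta\in\phi$ with $[\alpha,\beta]$ admissible, since $[\alpha\beta^{-m},\beta]=[\alpha,\beta]$.

Given $\alpha,\beta$ and $r>0$, a \emph{chain} is a finite sequence of points in which the successor of $x$ is at distance less than $r$ from $\alpha(x)$ or from $\alpha\beta(x)$. Sections \ref{lam}--\ref{approx} prove the following.

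\begin{proposition}\label{key}
After twisting the generators, there are an admissible $c$, a finite graph $K\subset S$, a neighborhood $W$ of $K\cup c^{-1}K$, and a finite set $V$ with disjoint closed disc neighborhoods $D_v$ missing $W$, such that:
\begin{itemize}
\item[(A0)] No orbit of $\langle A_2,B_2\rangle$ lies in $K$, and the fixed set of $c$ is nowhere dense.
\end{itemize}
Moreover, for each small $\delta$ there is a homeomorphism $b$ preserving $V$, independent of $\delta$ near $V$, with the following property. For all small $r$ and then all small $\eps$, there are an integer $m$ and homeomorphisms $\alpha\in\psi\phi^m$, $\beta\in\phi$ and $\xi$ such that:
\begin{itemize}
\item[(A1)] $d(\beta,b)<\eps$ and $d(\alpha\xi\beta\alpha^{-1},cb)<\delta$. The map $\xi$ is supported in the interior of a finite disjoint union $D$ of discs, which includes the $D_v$ and misses $W$.
\item[(A2)] $\alpha$ maps the complement of the $\eps$-neighborhood $V_\eps$ of $V$ into the $\delta$-neighborhood of $K$.
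\item[(A3)] For $x\notin V_\eps$, a chain leads from $\alpha(x)$ to an open set $\Omega$ with $\Omega\cap\beta\Omega\neq\emptyset$, in which there is a chain from any point to any other. These chains and their $\beta$-images lie in $W$.
\end{itemize}
\end{proposition}

The error in (A1) will be moved off $K$ by the second handle, shrunk by $\alpha^{-1}$, and then written as a product of commutators inside a leaf.

\begin{lemma}\label{push}
Assume (A0), and let $F$ be a generic finite set. There is a compact $O\subset S\setminus K$ such that every diffeomorphism $\eta$ close to the identity satisfies $\eta c=\eta_0c'$, where $\eta_0$ is supported in $O$, and $c'$ is admissible, close to $c$, and equal to $c$ near $F$.
\end{lemma}

\begin{proof}
Put $A=A_2$, $B=B_2$, $g_1=ABA^{-1}$ and $g_2=ABA^{-1}B^{-1}A^{-1}$. The $g_i$ generate $\langle A,B\rangle$. Replacing $A$ by $wA$ changes $c$ to $[w,g_1]c$. Replacing $B$ by $A^{-1}wAB$ changes $c$ to $[w,g_2]c$.

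Let $F'$ consist of $c(F)$ and its images under the $g_i^{\pm1}$. By genericity it misses $K$. Choose an open $U_0\supset F'$ that meets every orbit and whose closure $O$ misses $K$. Put $U_{j+1}=U_j\cup g^{-1}U_j$, with $g$ running cyclically through the $g_i^{\pm1}$. Then $U_j=S$ for some $j$.

Suppose $\eta$ is small and supported in a fixed compact subset of $U_{j+1}$. By (F3), $\eta=\eta'k$ with $\eta'$ supported in $U_j$ and $k$ in $g^{-1}U_j\setminus F'$. If $g=g_i$, make the move above with $w=k$. If $g=g_i^{-1}$, use $w=gk^{-1}g^{-1}$. The new error is $\eta'k(gkg^{-1})k^{-1}$ or $\eta'gkg^{-1}$, respectively. It is small and supported in a fixed compact subset of $U_j$, and $c$ is unchanged near $F$. The $g_i$ change only slightly, so we can continue down to $U_0$.
\end{proof}

The next lemma is a version of the standard filling of holes in foliations by commutators; compare \cite{KM,Me,Th}. We give the Schreier graph of $(\alpha,\beta)$ the ribbon structure coming from the one-holed torus.

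\begin{lemma}\label{tube}
Let $\alpha,\beta\in\Diff(S)$, and let $\Theta$ be a finite connected subgraph of genus at least two in the Schreier graph of their action. Suppose its vertices $x$ lie in disjoint discs $E_x$, with charts in which every edge of $\Theta$ is the identity. If $k$ is supported in the interior of one $E_x$, then $k[\alpha,\beta]=[\alpha',\beta']$ for some $\alpha',\beta'$ that are isotopic to $\alpha,\beta$ and agree with them off the discs.
\end{lemma}

\begin{proof}
In the suspension over the one-holed torus, the ribbon surface of $\Theta$ lies in a leaf and has a trivially foliated product neighborhood with disc fiber. Replace the foliation there by a foliated disc bundle, standard near the boundary of the disc, whose boundary holonomy is $k$ and is concentrated at the base corner over $x$. Such a bundle exists by (F1).
\end{proof}

\boldhead{Proof of Theorem \ref{main}, assuming Proposition \ref{key}}
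Choose generic points $y_v$ near the points $v\in V$. By (A0), the points $x_v=c(y_v)$ are distinct from all the $y_v$ and from $V$. Choose a union $D'$ of discs, one around each pair $\{v,y_v\}$, that misses the $x_v$ and satisfies $D'\cup bD'\subset\operatorname{int}\bigcup D_v$. Apply Lemma \ref{push} to $F=\{y_v\}$. Then take $\delta$, $r$ and $\eps$ sufficiently small, in that order.

We first build a graph $\Theta_v$ starting at $x_v$. A step of a chain is an approximate $\alpha$-edge, possibly preceded by an exact $\beta$-edge. Chains in $\Omega$ can split at any point, by leaving it along $\alpha$ and along $\beta$. They can merge at a point of $\Omega\cap\beta\Omega$, by arriving along $\alpha$ and along $\beta$. Any outgoing branch can be joined to any incoming one, and exchanging the two like branches at a vertex reverses its cyclic order. We can therefore realize a trivalent ribbon graph of genus two, with a tail that begins with the $\alpha$-edge at $x_v$.

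These are open conditions. Approximate $\alpha,\beta,\xi$ by generic diffeomorphisms and make all vertices of all the $\Theta_v$ distinct. By (F2), composing $\alpha$ on the left with a map of size at most $2\pi r$ makes every $\alpha$-edge exact. Every cycle contains an $\alpha$-edge, so adjusting the germs of $\alpha$ provides the charts required in Lemma \ref{tube}.

Since $r$ was chosen after $b$, the map $\alpha\xi\beta\alpha^{-1}$ is still close to $c\beta$. Lemma \ref{push} gives $\alpha\xi\beta\alpha^{-1}=\eta_0c'\beta$. By (A2), both $\alpha^{-1}(O)$ and $\alpha^{-1}c'(D)$ lie in $D'$. Thus $\xi_1=\alpha^{-1}\eta_0^{-1}\alpha\xi$ is supported in $D$, and
$$\alpha\xi_1\beta\alpha^{-1}=c'\beta.$$
For $u$ supported in $D'$, this equation is unchanged if we replace $\alpha$ by $\alpha u$ and $\xi_1$ by $u^{-1}\xi_1\beta u\beta^{-1}$, which is again supported in $D$. We may therefore assume that the discs $\alpha^{-1}c'(D)$ lie in arbitrarily small neighborhoods of the $y_v$. Put
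$$\xi_2=\alpha^{-1}c'\xi_1c'^{-1}\alpha,\qquad \beta_1=\xi_2\xi_1\beta.$$
Then $\alpha\beta_1\alpha^{-1}=c'\xi_1\beta$, so
$$[\alpha,\beta_1]=(c'\xi_2^{-1}c'^{-1})\,c'.$$
The first factor is supported as close as we like to the points $c'(y_v)=x_v$. The graphs $\Theta_v$ are intact, since their $\alpha$-edges start outside $D'$ and their $\beta$-edges end outside $D$. Lemma \ref{tube} removes this factor. \qed

\section{An invariant lamination}\label{lam}

Let $\Lambda$ be the union of the attracting laminations of $\phi$. Call a canonical reducing curve \emph{twisting} if a pure power of $\phi$ has nonzero twist coefficient there. Let $R$ be a maximal multicurve, possibly empty, preserved by both $\phi$ and $\psi$. Let $\lambda_0$ be the union of $\Lambda$, $R$ and the twisting curves.

Call the components of $S\setminus\lambda_0$ \emph{regions}. For a suitable $N$, each lifted region has all its ideal points fixed by a lift of $\phi^N$. By Nielsen realization and (F4), we may choose the hyperbolic metric on $S$ so that $\phi$ acts on the disjoint union of the regions by an isometry $f$ of finite order. A \emph{cone point} is a point fixed by a nontrivial symmetry of its region in $\langle f\rangle$.

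A spiral onto a closed leaf is \emph{standard} if it turns in the direction of the twist, for a twisting curve, and to the left otherwise. Let $\nu\supset\lambda_0$ be a lamination such that $\psi\nu$ contains no repelling lamination of $\phi$. Define
$$\mu_\infty(\nu)=\lim\phi^{Nn}\psi\nu,$$
a Hausdorff limit along a fixed ultrafilter. Let $T(\nu)$ be obtained from it by making all spirals standard. The action of the lifts of $\phi^N$ on the circle at infinity gives:
\begin{itemize}
\item[(T1)] $T$ preserves inclusions, and no leaf of $T(\nu)$ crosses $\lambda_0$.
\item[(T2)] If a loop in a region can be homotoped off $T(\nu)$, it can be homotoped off $\psi\nu$. A minimal component of $T(\nu)$ inside a region is a component of $\psi\nu$.
\end{itemize}
Indeed, endpoints converge monotonically to fixed points of these lifts. Crossings with a twisting curve become spirals, and crossings with a closed geodesic inside a region persist.

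\boldhead{Flexible and rigid regions}
Call a region \emph{flexible} if it is adjacent to $R$, or if its core is filled by an invariant non-orientable minimal lamination. Its \emph{inner lamination} is the adjacent part of $R$ in the first case. Otherwise it is one such minimal lamination, chosen equivariantly and so that its $\psi$-image is not a repelling lamination. Add a maximal invariant family of leaves with standard spirals, each having an end asymptotic to the inner lamination. This cuts the flexible regions into ideal polygons, and passes through their cone points of order two. Call the resulting lamination $\lambda_1$.

The other regions are \emph{rigid}. The quotient orbifold of a rigid region has complexity at most one, since in higher complexity a generic lamination has a complementary triangle. An invariant non-closed minimal lamination in a rigid region therefore fills its core and is orientable. By (G2) and (T2), no such lamination occurs in any $T(\lambda)$ below.

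\begin{proposition}\label{flag}
There is a $\phi$-invariant lamination $\lambda$, obtained from $\lambda_1$ by adding finitely many leaves with standard spirals, whose complement consists of ideal polygons, and such that in each rigid region:
\begin{itemize}
\item[(a)] $\lambda$ contains $\bigcap_k\phi^kT(\lambda)$;
\item[(b)] every closed leaf either has a $\phi$-translate in $\psi\lambda$ or separates the quotient orbifold.
\end{itemize}
\end{proposition}

\begin{proof}
Put $P(\lambda)=\bigcup_k\phi^kT(\lambda)$, and call a geodesic \emph{free} if it crosses no leaf of $P(\lambda)$. Consider invariant extensions $\lambda$ of $\lambda_1$ by finitely many leaves with standard spirals, which satisfy (b) and whose added leaves cross no free geodesic. Enlarging $\lambda$ shrinks the set of free geodesics, so it preserves these conditions for the old leaves. Take $\lambda$ maximal. The leaves in (a) are free and cross no free geodesic. They could be added, so (a) holds.

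In the universal cover of a rigid region, group the leaves of $P(\lambda)$ into classes connected by crossings, and take the convex hull of each class. No free geodesic enters the interior of a hull, and the boundary leaves of the hulls are free. A non-closed boundary leaf ends in spikes of its hull, each of which is the end of a leaf of $P(\lambda)$. Its spirals are therefore standard. By maximality, all boundary leaves belong to $\lambda$, except possibly closed ones that violate (b). This exception occurs only when the quotient is a one-holed torus.

Let $Z$ be a component of $S\setminus\lambda$ that is not a disc. We claim that its loops can be homotoped off $P(\lambda)$. Otherwise $Z$, cut along the exceptional curves if there are any, lies in a hull. We could then add an orbit of arcs joining spikes or closed boundary components of $Z$. In the exceptional case we use the arc parallel to the exceptional curve. This contradicts maximality.

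Let $Z^*$ be the essential subsurface carrying the loops of $S\setminus\lambda$. By (T2), $\psi^{-1}Z^*\subset Z^*$ up to isotopy, so equality holds. Thus $\partial Z^*$ is preserved by $\phi$ and $\psi$, and it lies in $R$ by maximality of $R$. But the regions adjacent to $R$ have been cut into polygons. Also $Z^*\neq S$, since $\lambda_1\neq\emptyset$ by (G1). Hence $Z^*$ is empty.
\end{proof}

\section{Commutators and train tracks}\label{track}

Each generator occurs twice in $c$, and the relative position of two laminations does not depend on the hyperbolic metric. This lets us control $c$ along a track.

\begin{proposition}\label{realize}
Let $\mu$ be a geodesic lamination, and let $\mu'$ be its image under the common mapping class of the inverses of admissible maps. Suppose neighborhoods of $\mu$ and $\mu'$ are foliated transversely to them, except that near some closed leaves the foliation may consist of equidistant circles. Then there are an admissible $c$ and a track $K$ carrying $\mu$ that satisfy (A0) and the following. The tracks $K$ and $c^{-1}K$ lie in the given neighborhoods, contain the respective closed leaves, and are transverse to the foliations away from the exceptional circles.
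\end{proposition}

We allow branches to end on closed leaves at small nonzero angles.

\begin{proof}
Let $\mu=\mu_0,\mu_1,\dots,\mu_l=\mu'$ be the successive images of $\mu$ under the letters of the word $c^{-1}$. Each generator takes one pair $(\mu_i,\mu_j)$ to another. For each generator, choose a path of hyperbolic metrics from the given metric to its pullback.

\emph{Marked points.} Mark a point on each minimal component of $\mu_0$ and transport it through the successive letters. Along the path for $(\mu_i,\mu_j)$, the point of $\mu_i$ stays on its leaf, within one interval complementary to the crossings with $\mu_j$. It also stays distinct from the marked points of $\mu_j$. Crossings are nowhere dense in a leaf, so generic choices allow this at every stage.

\emph{Graphs.} In each metric, define a graph $K_i$ as follows. For a non-closed minimal component, take a short transversal at the marked point and one first return segment in each parallel class. Use corresponding leaves in all metrics and for all $i$. Include the closed leaves. Stop each end of an isolated leaf when it meets a transversal, or after many turns around a closed leaf. In the latter case move its endpoint onto the closed leaf near the marked point, using distinct points for distinct ends, and straighten the segment.

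If the transversals are short and the number of turns is large, no vertex of $K_i$ passes through an edge of $K_j$ along the path. Indeed, a marked point is either at a definite distance from $\mu_j$ or on a component shared with $\mu_j$. Near a shared non-closed component the edges follow leaves, whose transverse order is constant. A shared closed leaf meets the other edges only at their endpoints.

By isotopy extension, each generator has a representative taking its pair of graphs to the corresponding pair. By uniqueness of collars, we can make these representatives preserve distance to the closed leaves near those leaves, and match transverse foliations near the transversals. At $i=0$ and $i=l$ we use the given foliations. Smoothing each transversal into a switch gives $K$.

\emph{General position.} Transversality survives $C^\infty$-small changes of $A=A_2$ and $B=B_2$ that do not change the $c^{-1}$-images of the closed leaves. Call a circle \emph{pinned} for a generator if it is a closed leaf in one of its two source graphs.

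Suppose $A$ and $B$ permute a family of $q$ closed leaves of $K$, pinned for both. Compose them with translations of the normal coordinate near these circles. There are $2q$ parameters, and keeping the $c^{-1}$-images fixed imposes $q$ linear conditions. A small nonzero solution destroys the invariance of the family, moving some pinned circles to parallel ones. Repeat until no such family remains.

Now perturb $A$ and $B$ generically, keeping the image of each pinned circle. Then $K\cap A^{-1}K$ consists of pinned circles and finitely many points, and likewise for $B$. The set of points whose orbits lie in $K$ is therefore finite.

Consider such an orbit. An edge of its Schreier graph imposes at least one independent equation, unless it starts at a crossing of two pinned circles. In that case neither of its ends can move. Every other point has one degree of freedom along $K$ and four edge ends. So generically the orbit does not exist, unless all its edges start at such crossings.

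We remove this last possibility beforehand, by moving the $A^{-1}$-image of a closed leaf slightly near one point of the orbit. The crossings there are transverse, so $A$ and $B$ can be adjusted to match. The source crossing and the target crossing of $A$ near that point are then distinct. Finally, the fixed set of $c$ is nowhere dense for a generic perturbation.
\end{proof}

\section{Approximate conjugacies}\label{approx}

We now prove Proposition \ref{key}. The fibers of a train track neighborhood are called \emph{ties}. We also allow annuli whose ties are circles.

\begin{lemma}\label{tie}
Suppose two embeddings of a lamination, or of a fibered neighborhood, are transverse to the ties and isotopic in $S$, and corresponding leaves cross the same ties. Then a homeomorphism preserving each tie and isotopic to the identity takes one to the other.
\end{lemma}

\begin{proof}
In the universal cover, the order in which two disjoint leaves cross a tie is determined by the isotopy class. So the induced correspondence on each tie is monotone. Extend it linearly over the gaps.
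\end{proof}

\boldhead{A horizontal foliation}
Take $\lambda$ from Proposition \ref{flag}, and put $\mu_\infty=\mu_\infty(\lambda)$. A closed leaf of $\lambda$ is a \emph{neck} if it is twisting or has a $\phi$-translate in $\psi\lambda$. All curves of $R$ are necks. The other closed leaves are \emph{transit curves}. Cut the regions along the necks. In the regions, let $Q$ be the union and $Q^\circ$ the intersection of the $f$-translates of $\mu_\infty$. In a rigid region the leaves of $Q^\circ$ are leaves of $\lambda$, up to the direction of spiraling at necks.

We first move the cone points off $Q\setminus Q^\circ$. If a leaf of $\mu_\infty$ through a cone point is not in $Q^\circ$, its sequence of $f$-images leaves $\mu_\infty$ before closing up. So a $C^1$-small map $u$, supported near these points, pushes $\mu_\infty$ off them and agrees with $fuf^{-1}$ near those at which $\mu_\infty$ and $f\mu_\infty$ share a leaf. At the remaining points the two laminations are transverse or disjoint. Hence a bi-Lipschitz map $k$ near the identity takes $(\mu_\infty,f\mu_\infty)$ to $(u\mu_\infty,fu\mu_\infty)$. Replace $f$ by $k^{-1}fk$, which still takes $\mu_\infty$ to $\phi\mu_\infty$. Near these points transversality is meant in the Lipschitz sense.

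Beside each boundary leaf of $\Lambda$ draw a long thin disc missing $Q$, called a \emph{slit}. The slits bound a fibered neighborhood of $\Lambda$, whose ties are horocyclic in the spikes. The class $\phi$ stretches long segments of $\Lambda$ by a definite factor. So for long slits it has a representative $b_0$ that maps this neighborhood into itself, takes ties into ties, and expands lengths along $\Lambda$. We let $b_0$ push horocycles outward deep in the spikes, preserve distance to the necks in their collars, and equal $f$ on the rest of the regions outside the slits.

In a rigid region, take the arc system formed by the isolated leaves of $\lambda$ and one arc parallel to each boundary leaf of $\Lambda$, beyond its slit. Leaves spiraling onto transit curves must be replaced. These curves separate a quotient of complexity at most one, and their spirals turn left on both sides. So every branch of the track of $\lambda$ lies on a train path with ends at spikes or necks. A generic positive invariant weight system then gives a filling system of arcs crossing the transit curves, which we use instead. Its images under high powers of the left twist $\tau$ about the transit curves are carried by arbitrarily thin neighborhoods of $\lambda$. We support $\tau$ equivariantly in annuli that miss $Q^\circ$ and the crossings of $Q$.

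Put a \emph{center} in each complementary polygon, equivariantly and off $Q$, and let $\Gamma$ be the dual graph. It cuts the region into strips going out the spikes and annuli adjacent to necks. Foliate these by curves parallel to $\Gamma$. In a flexible region choose centers in the same way, but draw only the part of $\Gamma$ that cuts off the spikes, necks and slits. This leaves an unfoliated compact subsurface. Let $Y$ be the union of these subsurfaces, and $V$ the set of centers.

Together with the ties near $\Lambda$, we obtain a $b_0$-invariant \emph{horizontal foliation} outside $Y$ and the slits. Its domain consists of a \emph{cylinder} around each neck and the \emph{expanding zone}, which is the neighborhood of $\Lambda$ together with the strips.

After an equivariant isotopy, this foliation is transverse to $Q$ near $Q^\circ$, near the crossings of $Q$, and in the spikes and collars, apart from the necks themselves. Here we use that the crossings have totally disconnected closure. The remaining tangencies, and the part of $Q$ in the support of $\tau$, lie in the middles of finitely many disjoint thin flow boxes, freely permuted by $f$. Each orbit of boxes contains one that misses $\mu_\infty$, since their leaves are not in $Q^\circ$. This is the purpose of Proposition \ref{flag}(a).

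A thin neighborhood $W$ of $Q\cup\lambda_0$ now has $b_0$-invariant ties transverse to $Q$ off the necks. They are horizontal except in $Y$ and in the middles of the boxes. We take $W$ disjoint from the slits and from discs $D_v$ around the centers.

\boldhead{The map $b$}
Twist the generators so that $\mu=\psi\lambda$ is very close to $\mu_\infty$. The class of $c\phi=\psi\phi\psi^{-1}$ preserves $\mu$, so $\mu'=\phi\mu$. Proposition \ref{realize} gives $c$ and $K$.

Given $\delta$, draw a lamination $L$ isotopic to $\mu$ and very close to $K$, with the same closed leaves. Both $b_0L$ and $c^{-1}L$ are transverse to the ties, except very near closed leaves that are necks. By Lemma \ref{tie}, composing $b_0$ with a map along the ties gives $b$ with $bL=c^{-1}L$ outside thin collars of those leaves.

We claim that $b$ preserves a horizontal foliation. In each orbit of boxes, redefine $b$ along the ties of a box that misses $L$, so that the return map to its middle is the identity. Then $b$ is conjugate to $f$ on the middles, by a map that preserves each tie. Taper this map to the identity along the ties at the ends of the boxes, where the ties are horizontal. Transport $f$, $b_0$, $\tau$ and the foliation by the resulting homeomorphism. Now $b$ and $b_0$ differ outside $Y$ only by a horizontal motion, and $b$ commutes with $\tau$. In particular, we may later replace the foliation by its image under any power of $\tau$.

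It remains to define $b$ in the thin collars, which we take much thinner than $\delta$. There we let it map level circles to level circles. These circle maps can follow any prescribed path, provided the change is spread over many turns of the spirals of $L$. Then $cb(L)$ remains transverse to the radial arcs, and Lemma \ref{tie} gives a homeomorphism $\chi$ with
$$\chi(L)=L,\qquad d(\chi,cb)<\delta/3.$$
We use this freedom to arrange the following.
\begin{itemize}
\item[(i)] Near the closed leaf, the circle maps do not depend on the level.
\item[(ii)] On both sides of each curve of $R$, for several turns, $\chi$ permutes the spirals by a finite order map of radial arcs, without drifting along them.
\item[(iii)] In the cylinder of a non-twisting neck $\gamma$ there are two \emph{turning levels}, chosen equivariantly. Near them the first return map of $b$ is independent of the level and conjugate to the corresponding power of $\chi$ on the leaf $\psi\gamma$ of $L$. The conjugacy matches the lifts to $\R$ determined by a common lift of the power of $\phi$.
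\end{itemize}
For (iii), note that the orbit of $\gamma$ contains a leaf of $L$, by the definition of a neck. So one factor of the return map is at our disposal. These choices do not affect $\chi$ on closed leaves. Before arranging (iii), we approximate $b$ in the cylinders by a diffeomorphism preserving the horizontal foliation.

\boldhead{Plateaus}
Fix $r$ and $\eps$; below we suppress constant multiples of $\eps$. Let $U$ be a fibered neighborhood of $L$, with ties shorter than $\eps$ that are radial near closed leaves. Let $p$ be its projection to the space of ties. After an $\eps$-small change, $\chi$ maps a smaller such neighborhood $U'$ into $U$, taking ties into ties.

For each orbit of flexible regions we find a finite system $I$ of transversals to $L$, freely permuted by $\chi$ with the same order as $f$ has on those regions. If the inner lamination is in $R$, use (ii) to choose radial arcs that cross each spiral twice. Otherwise the corresponding power of $\chi$ preserves each oriented leaf of the copy of the inner lamination. If it had no fixed point there, its direction of motion would orient that lamination. So it has a fixed point, and hence fixes $L$ along a short tie. Let $I$ be the orbit of a very short generic part of this tie.

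Cutting the leaves at $I$ gives a ribbon graph. Its vertices are the components of $I$, and its edges lead to $I$, to spikes, or to necks. Its complement consists of the old polygons and some bigons. Transfer it to $Y$ by $\psi^{-1}$, make it $f$-invariant by an isotopy, and give each bigon an extra center outside $W$.

Complete $\Gamma$ to the dual graph, with the arcs dual to outgoing edges along $\partial Y$. Isotope the new arcs equivariantly so that they cross $W$ along ties and pass through a point of each component of $I$ lying in $Y$. They cut $Y$ into discs, which we call \emph{plateaus}. The map $b$ permutes the plateaus, and it permutes thin horizontally foliated strips around the new arcs.

\boldhead{The conjugacy}
Choose vertical lines transverse to the horizontal foliation. Compose $b_0$ and $b$ with an $\eps$-small equivariant push away from $\Gamma$ in the strips of the expanding zone, and call the results $b_1$ and $b_2$. Under iteration of $b_1$, every vertical segment in that zone eventually grows without bound.

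For a large multiple $m$ of $N$, we define an embedding $\alpha$ of $S\setminus V_\eps$ in the class $\psi\phi^m$. Its image lies in $U'$, enlarged by thin rectangles around $I$. We specify $p\alpha$, since any monotone reparametrization of the vertical arcs of such an embedding gives another.
\begin{itemize}
\item Each plateau maps to the rectangle around its component of $I$.
\item In a strip of width less than $\eps$ around an edge of $\Gamma$, vertical arcs follow the corresponding leaf segment or train path of $L$. Here we first apply a power of $\tau$ large enough that these paths are carried by $U'$.
\item On the expanding zone, $\alpha=Eb_1^m$. The map $E$ is a fixed embedding in the class $\psi$ taking ties into ties. It is defined after cutting along vertical segments that start at the centers and at the tips of the slits. For large $m$, the preimages of these cuts lie in $V_\eps$ or near the slits. The slits and their cuts map to thin bigons in $U'$.
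\item On a cylinder with angle $t$ and height $u$, away from its ends, $p\alpha=t+w(u)$ in the circle of ties of the corresponding closed leaf. For a twisting neck, $w$ is linear and accounts for the twisting of $\phi^m$. Its sign agrees with the standard spirals. For any other neck, $w$ has total change zero and very large slopes, which change sign at the two turning levels. Near those levels we choose $t$ using the conjugacy in (iii).
\end{itemize}
The complement of the image consists of discs, so $\alpha$ extends to a homeomorphism satisfying (A2). Let $D$ consist of the $D_v$ and small disc neighborhoods of the slits and the extra centers.

The maps $\chi$ and $\phi$ induce corresponding permutations of the lifted leaves of $L$ and $\lambda$. Hence there is a constant $C$, independent of $m$ and of the slopes, with the following property. If $b_2(x)\notin D$, then $p\chi\alpha(x)$ lies within distance $C$ of $p\alpha b_2(x)$, along the path followed by the vertical line through $b_2(x)$. In the expanding zone this is the fixed discrepancy between $\chi E$ and $Eb_1$. In a cylinder it is bounded by the displacements of the circle maps involved.

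Define $\beta(x)$ by sliding $b_2(x)$ vertically until
$$p\alpha\beta(x)=p\chi\alpha(x),$$
and put $\beta=b$ on the plateaus. Once $m$ and the slopes are large, vertical segments of length $\eps$ in the expanding zone and the cylinders have images longer than $C$. The slide vanishes at the boundary of a plateau because $\chi$ permutes $I$, and at a turning level by (iii). So every slide is shorter than $\eps$.

The slide is also monotone on each vertical line. Outside the cylinders this holds because $b_2$ permutes the level sets of $p\alpha$. In the cylinders it holds because the slope of $w$ dominates the derivatives of $b$. Thus $\beta$ extends over $D$ to a homeomorphism $\eps$-close to $b$.

By Lemma \ref{tie}, $\alpha\beta=\sigma\chi\alpha$ outside $\beta^{-1}D$, for a homeomorphism $\sigma$ that preserves the rectangles around $I$ and each tie of $U$ outside them. These sets are much smaller than $\delta$. So $\xi=\alpha^{-1}\sigma\chi\alpha\beta^{-1}$ satisfies (A1).

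\boldhead{Recurrence}
It remains to prove (A3). Chains from $\alpha(x)$ stay near $K$, so they and their $\beta$-images lie in $W$. By compactness, some chain reaches an open set $\Omega$ that no chain leaves and in which all points can be reached from one another.

We claim that $\Omega$ contains the $r/2$-neighborhood of a minimal component $M$ of $L$. A ball inside a plateau maps near $I$, and by the choice of $\Gamma$ an $r/2$-ball there is not inside a plateau. So $\Omega$ contains either a vertical segment of definite length in a cylinder or the expanding zone, or a segment crossing a strip. Its $\alpha$-image is $r/2$-dense in a minimal component, or else lies in a cylinder, where we repeat the argument. This proves the claim.

Let $Z$ be the essential subsurface filled by the loops in $\Omega$. Since $\alpha\Omega$ and $\alpha\beta\Omega$ lie in $\Omega$, both $\psi\phi^m$ and $\psi\phi^{m+1}$ map $Z$ into itself up to isotopy. Hence $\phi$ and $\psi$ preserve $Z$.

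Suppose $\Omega\cap\beta\Omega=\emptyset$. Two disjoint open sets then fill $Z$, so $Z$ is a union of annuli. Thus $M$ is a closed leaf, and $M\subset R$ by maximality of $R$. By the formula for $\alpha$ on cylinders, the set of curves of $R$ whose $r/2$-neighborhoods lie in $\Omega$ is preserved by $\psi\phi^m$ and $\psi\phi^{m+1}$, hence by $\phi$. But $b$ permutes these curves and $\beta$ is $\eps$-close to $b$, so $\Omega$ meets $\beta\Omega$. This contradiction completes the proofs of Proposition \ref{key} and Theorem \ref{main}. \qed

\section{Fibers of genus two}\label{genustwo}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\phi=\rho(b_1)$ be the given monodromy. If a power of $\phi$ is a nontrivial multitwist, every pair $(\psi,\phi)$ is good.

If $\phi$ is pseudo-Anosov and $(\psi,\phi)$ is not good, then $\psi$ exchanges the two laminations of $\phi$. The simple loops crossing $b_1$ once at the base point generate $\pi_1(\Sigma)$ together with $b_1$. So either some pair is good, or the image of $\rho$ is virtually cyclic. An infinite virtually cyclic group is finite-by-$\Z$ or an amalgam of two finite groups. It lifts to $\Diff(S)$ because finite subgroups have realizations \cite{Ke}, which are unique up to conjugacy by maps isotopic to the identity.
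\end{proof}

\begin{twothm}
If $g=2$, then every homomorphism $\pi_1(\Sigma)\to\Mod(S)$ lifts to $\Diff(S)$.
\end{twothm}

\begin{proof}
Every reducible class of finite order satisfies (G1). Indeed, its quotient orbifold has complexity at least two, or is a sphere with cone orders $(3,3,3,3)$, $(2,2,4,4)$ or $(2,2,3,3)$. In the latter cases the cover does not factor through the double cover branched at all four points, so minimal filling laminations lift to non-orientable ones. By Theorem \ref{main}, we are done as soon as
\begin{itemize}
\item[$(*)$] some nonseparating simple loop has reducible monodromy with no pseudo-Anosov piece.
\end{itemize}

Choose $b_1$ in the kernel of $\pi_1(\Sigma)\to H_1(\Mod(S))=\Z/10$. An irreducible periodic class descends to a rotation of order $6$, $5$ or $4$ of the sphere with six marked points. The standard rotations of these orders have images $5$, $6$ and $5$ in $\Z/10$, so no such class is in the kernel. By $(*)$ and Corollary \ref{cor}, we may assume that $\phi=\rho(b_1)$ is reducible and that (G2) fails for a pseudo-Anosov piece $Z_1$.

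If $Z_1$ is a two-holed torus or a four-holed sphere, it is the only piece. Then $\psi$ preserves it and exchanges its two laminations. So $\psi$ has finite order on $Z_1$, and $(*)$ holds.

Otherwise $Z_1$ is a one-holed torus, as is its complement $Z_2$, and both $\phi$ and $\psi$ preserve $\partial Z_1$. Change the basis of the handle so that $\psi$ preserves each $Z_i$. If the new pair is not good and $(*)$ fails, then after relabeling $\psi$ reverses a hyperbolic return map of $\phi$ on $Z_1$, and is hyperbolic on $Z_2$. Let $P,P'\in\SL(2,\Z)$ be its actions on $Z_1$ and $Z_2$. Then $P^2=-1$.

If $\phi$ preserves each $Z_i$, exchange the roles of the two loops. We are done unless $\phi$ reverses $P'$ on $Z_2$. In that case $\psi\phi$ has finite order on both sides, and $(*)$ holds.

If $\phi$ exchanges the $Z_i$, identify $Z_2$ with $Z_1$ by $\phi$, and let $X$ be the hyperbolic return map of $\phi$. The return map of $\psi^k\phi$ on $Z_1$ is $P^kXP'^k$. Unless $(*)$ holds or $(\psi,\psi^k\phi)$ is good, this matrix is reversed by $P$, so $\tr(P^{k+1}XP'^k)=0$. Taking $k=1,3$ gives $\tr(XP')=\tr(XP'^3)=0$. Since $P'$ is hyperbolic, this forces $\tr X=0$, a contradiction.
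\end{proof}

\begin{remark}
Condition (G2) is used only in Section \ref{lam}. It prevents a non-closed $\phi$-periodic component of $\psi\lambda$ from being forced into tangency with the horizontal foliation. In higher genus we do not know that a change of generators always avoids this, or always avoids the failure of (G1), when the monodromy group is not virtually abelian.
\end{remark}

\begin{problem}
For $g\geq3$, describe the homomorphisms $\pi_1(\Sigma)\to\Mod(S)$ for which no pair of loops is good. Do they all lift to $\Diff(S)$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{Ba} R. \.I. Baykur, \emph{Flat bundles and commutator lengths}, arXiv:1206.3512.
\bibitem{BCS} M. Bestvina, T. Church and J. Souto, \emph{Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. 88 (2013).
\bibitem{Bo} J. Bowden, \emph{Flat structures on surface bundles}, Algebr. Geom. Topol. 11 (2011).
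\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).
\bibitem{CF} A. Calderon and J. Farre, \emph{Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow}, Geom. Topol. 28 (2024).
\bibitem{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge, 1988.
\bibitem{EE} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).
\bibitem{EK} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{HT} M. Handel and W. Thurston, \emph{New proofs of some results of Nielsen}, Adv. Math. 56 (1985).
\bibitem{Ke} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).
\bibitem{KM} D. Kotschick and S. Morita, \emph{Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology 44 (2005).
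\bibitem{MT} K. Mann and B. Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.
\bibitem{Ma} V. Markovi\'c, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).
\bibitem{Me} G. Meigniez, \emph{Quasicomplementary foliations and the Mather--Thurston theorem}, Geom. Topol. 25 (2021).
\bibitem{Mo} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).
\bibitem{NS} Z. Nitecki and M. Shub, \emph{Filtrations, decompositions, and explosions}, Amer. J. Math. 97 (1975).
\bibitem{PH} R. Penner with J. Harer, \emph{Combinatorics of train tracks}, Princeton, 1992.
\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).
\bibitem{Th} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. 49 (1974).
\end{thebibliography}

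\end{document}
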